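\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tfr}{\mathfrak{t}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathbf{P}\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[The Hitchin connection and the Johnson filtration]{The monodromy of the Hitchin connection on the Johnson filtration}
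\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple, simply connected complex group, let $g\geq 2$ and put $d=(g-1)\dim G$. We show that every non-trivial element of the $(4d+4)$-th Johnson subgroup of the mapping class group of genus $g$ has infinite order in the monodromy of the Hitchin connection on generalized $G$-theta functions, at all but finitely many levels. This proves the Andersen--Masbaum--Ueno conjecture for all elements of an infinite normal subgroup.
\end{abstract}

\maketitle

\section{Introduction}

We fix a simple, simply connected complex algebraic group $G$ and an integer $g\geq 2$, and we put $d=(g-1)\dim G$. Consider a holomorphic family $\pi:\cC\to\cB$ of compact Riemann surfaces of genus $g$ over a connected complex manifold. The generalized $G$-theta functions of level $l$ on the fibers form a vector bundle $\cZ_l$, which carries Hitchin's projectively flat connection \cite{H}. Its monodromy representation
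$$\rho_l:\pi_1(\cB,b)\longrightarrow \PGL(\cZ_{l,b})$$
factors through the topological monodromy, which takes values in the mapping class group $\Gamma_g$. For $G=\SL(2)$, Laszlo, Pauly and Sorger \cite{LPS} found one loop, in a family of hyperelliptic curves, whose image has infinite order whenever $l\neq 1,2,4,8$.

We write $\cI_g=\cJ_g(1)\supset\cJ_g(2)\supset\cdots$ for the Johnson filtration of the Torelli group (see section \ref{johnson}). Its terms are infinite normal subgroups of $\Gamma_g$. We prove:

\bigskip

{\bf Theorem.} {\em Let $\pi:\cC\to\cB$ be any family, and let $\xi\in\pi_1(\cB,b)$ be any loop whose topological monodromy is a non-trivial element of $\cJ_g(4d+4)$. Then $\rho_l(\xi)$ has infinite order for all but finitely many levels $l$.}

\bigskip

{\bf Corollary.} {\em Suppose that two loops in $\cB$ act trivially on the homology of the fiber and that their topological monodromies do not commute. Then there is a loop $\xi$ such that, for all sufficiently large $l$, the element $\rho_l(\xi)$ has infinite order and the image of $\rho_l$ contains a non-abelian free group.}

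\bigskip

For $G=\SL(2)$ the subgroup in the Theorem is $\cJ_g(12g-8)$. Explicit loops are given in Remark \ref{examples}.

\bigskip

In Topological Quantum Field Theory the infiniteness of the image goes back to Funar \cite{F}, and the first element of infinite order to Masbaum \cite{Mas}. A good deal is now known about the image at a fixed level in rank two. There are density theorems for $l+2$ prime \cite{LW}, \cite{DGS}, and Funar and Kohno \cite{FKo} found free subgroups in the images of the Johnson subgroups. Eyssidieux and Funar \cite{EF} showed that such representations, when infinite, stay infinite on every non-isotrivial algebraic family. These results do not tell whether a given loop has infinite order.

That question is the subject of a conjecture of Andersen, Masbaum and Ueno \cite{AMU}: a mapping class with a pseudo-Anosov piece should have infinite order at all large levels. The conjecture is known for the four-holed sphere \cite{AMU} and the one-holed torus \cite{S}, for certain braids \cite{EJ} and point-pushing maps \cite{MS}, and for families of examples whose mapping tori have exponentially growing quantum invariants \cite{DK}, \cite{BDKY}. For a general non-central mapping class, asymptotic faithfulness \cite{A}, \cite{FWW} gives only that its image is eventually non-trivial. To our knowledge the Theorem provides the first infinite normal subgroup of $\Gamma_g$ on which the conjecture holds. It applies to every $G$ and needs no arithmetic condition on the level.

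\bigskip

The proof takes place entirely in the unitary representation and uses no growth of Galois conjugates. If $\rho_l(\xi)$ has finite order, the ratios of its eigenvalues are roots of unity of degree $O(l^{2d+1})$. Those different from $1$ are therefore at distance at least about $l^{-2d-1}$ from $1$. On the other hand, we construct operators localized near the trivial $G$-local system, which an element of $\cJ_g(m)$ moves by only about $l^{-m/2}$. For large $m$ these two facts force the element to fix the operators up to an error smaller than every power of $l$. We show that only the identity can do so.

Several ingredients have antecedents. Vectors localized at the scale used here appear for the torus in Freedman--Krushkal \cite{FKr}. Tsuji \cite{Ts} studied the Torelli group through the augmentation filtration of the skein algebra. The representations obtained by moving a marked point are those of Koberda--Santharoubane \cite{KS}. Detecting a mapping class by applying curve operators to the vector of a handlebody is the idea of \cite{FWW}.

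\bigskip

The Theorem has two limitations. Unlike \cite{LPS}, it gives no list of exceptional levels, and no list independent of the loop can exist (Remark \ref{examples}). Moreover it falls short of the full conjecture: the method needs the mapping class to lie deep in the Johnson filtration.

\section{Review of mapping class groups and the Johnson filtration}

\subsection{Curves and handlebodies}

Let $\Sigma$ be a closed oriented surface of genus $g$. A \emph{curve} is a simple closed curve, and $T_\gamma\in\Gamma_g$ is the Dehn twist along $\gamma$. We fix Lickorish's curves $a_1,b_1,\dots,a_g,b_g$ and $c_1,\dots,c_{g-1}$, whose twists generate $\Gamma_g$ \cite{FM}. Here $a_i$ meets $b_i$ once, the sets $a_i\cup b_i$ are pairwise disjoint, and $a_i,c_i,a_{i+1}$ bound a pair of pants. Let $H$ be the handlebody with boundary $\Sigma$ in which the $a_i$ bound discs.

\begin{lem}\label{meridians}
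Let $N\subset\cI_g$ be a normal subgroup of $\Gamma_g$. If $\psi(a_1)$ is null-homotopic in $H$ for every $\psi\in N$, then $N$ is trivial.
\end{lem}

\begin{proof}
Otherwise $N$ is infinite, since $\cI_g$ is torsion-free. An infinite normal subgroup of $\Gamma_g$ contains a pseudo-Anosov element $\psi$ \cite[Chapter 7]{I}. For $\tau\in\Gamma_g$ the curves $\tau\psi^n\tau^{-1}(a_1)$ bound discs in $H$, by Dehn's lemma. In the space of projective measured foliations they converge to the image under $\tau$ of the attracting foliation of $\psi$. Every $\Gamma_g$-orbit in that space is dense \cite[Expos\'e 6]{FLP}. So the curves bounding discs in $H$ are dense. But their closure has measure zero \cite{Mr}, \cite{Ke}.
\end{proof}

\subsection{The Johnson filtration}\label{johnson}

Choose a closed disc $D\subset\Sigma$ and a point $p\in\partial D$. Let $\Sigma^\circ$ be the complement of the interior of $D$. The group $F=\pi_1(\Sigma^\circ,p)$ is free on $2g$ simple loops which meet $D$ only at $p$ and are isotopic to the $a_i$ and $b_i$. We call them the \emph{standard loops}. Let $F_1=F$, $F_{n+1}=[F,F_n]$ be the lower central series.

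We define $\cJ_g(m)\subset\Gamma_g$ as the group of classes represented by a diffeomorphism $\phi$ which is the identity near $D$ and acts trivially on $F/F_{m+1}$. It is normal in $\Gamma_g$. One has $[\cJ_g(m),\cJ_g(n)]\subset\cJ_g(m+n)$, and twists along separating curves lie in $\cJ_g(2)$. We need two properties of such a representative $\phi$.

First, let $I\subset\ZZ F$ be the augmentation ideal. Since $F_{m+1}\subset 1+I^{m+1}$, we have $\phi(w)-w\in I^{m+1}$ for all $w\in F$. Hence $(\phi-1)I^n\subset I^{n+m}$ for $n\geq 1$, and
\begin{equation}\label{augmentation}
(\phi-1)^n w\in I^{nm+1}\qquad (w\in F,\ n\geq 1).
\end{equation}

Second, fix a nowhere vanishing vector field on $\Sigma^\circ$. If $m\geq 2$, then $\phi$ preserves it up to homotopy relative to $p$. Indeed, the change of winding numbers is the Chillingworth class of $\phi$. This class is a contraction of the Johnson homomorphism \cite{J}, which vanishes on $\phi$. (The case $g=2$ reduces to $g=3$ by adding a handle.)

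\section{Conformal blocks and curve operators}

\subsection{General set-up}

Let $P$ be the weight lattice of $G$, $P_+$ the set of dominant weights, $W$ the Weyl group and $\varrho$ the half-sum of the positive roots. We give $\tfr=P\otimes\RR$ the invariant scalar product for which long roots have square length $2$. Let $Q^\vee\subset\tfr$ be the lattice dual to $P$, let $P_l\subset P_+$ be the set of weights of level at most $l$, and put $k=l+h^\vee$, where $h^\vee$ is the dual Coxeter number. For $\lambda\in P_l$ we put
$$x_\lambda=\frac{\lambda+\varrho}{k},\qquad \theta_\lambda=\exp\Big(i\pi\,\frac{|\lambda+\varrho|^2-|\varrho|^2}{k}\Big).$$
The points $x_\lambda$ lie in the fundamental alcove, whose closure meets $Q^\vee$ only at $0$. The simple module $V_\mu$ has dual $V_{\mu^\dagger}$ and character $\chi_\mu(x)=\sum_\nu e^{2i\pi(\nu,x)}$, where $\nu$ runs over its weights with multiplicity.

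The Hitchin connection agrees with the WZW connection \cite{L}; see \cite{LPS}, \cite{BMW} for $g=2$. The monodromy of the latter is the Reshetikhin--Turaev representation attached to the quantum group of $G$ at level $l$. For $\SL(r)$ this is proved in \cite{AU2}. For arbitrary $G$ and large $l$ it follows from Finkelberg's equivalence \cite{Fi}, since a modular functor is determined by its genus zero part \cite{AU1}, \cite{BK}. From now on we work with this representation
$$\rho_l:\Gamma_g\longrightarrow\PGL(\cV_l),$$
which is unitary \cite{Ki}, \cite{W}. For $A\in\End(\cV_l)$ we write $\phi\cdot A=\rho_l(\phi)A\rho_l(\phi)^{-1}$. This is a linear action of $\Gamma_g$. It preserves the operator norm $\|A\|$ and the Hilbert--Schmidt norm.

\subsection{Standard properties}

We list what we use from the construction in \cite{Tu}, \cite{BK}. Properties (V1) and (V2) also hold when $\Sigma$ carries framed marked points labelled by weights, for curves avoiding these points.

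\medskip

(V1) \emph{Factorization.} An oriented curve $\gamma$ determines orthogonal projectors $\Pi_\gamma(\lambda)$, $\lambda\in P_l$, with sum $1$. We say that the image of $\Pi_\gamma(\lambda)$ has \emph{weight $\lambda$ along $\gamma$}. Reversing $\gamma$ replaces $\lambda$ by $\lambda^\dagger$. The projectors of disjoint curves commute, and $\phi\cdot\Pi_\gamma(\lambda)=\Pi_{\phi(\gamma)}(\lambda)$. The twist $T_\gamma$ acts by
$$\Theta_\gamma=\sum_\lambda\theta_\lambda\Pi_\gamma(\lambda).$$
Weights $\lambda,\mu,\nu$ occur together on the boundary of a pair of pants only if $(V_\lambda\otimes V_\mu\otimes V_\nu)^G\neq 0$, which implies $|\nu^\dagger-\lambda|\leq|\mu|$. Here a marked point counts as a boundary curve.

\medskip

(V2) \emph{Curve operators.} Labelled ribbon tangles in $\Sigma\times[0,1]$ define linear maps, compatibly with composition, adjoints and diffeomorphisms of $\Sigma$. For a function $h$ on $\tfr$ we put
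$$h(\gamma)=\sum_{\lambda\in P_l}h(x_\lambda)\Pi_\gamma(\lambda).$$
With suitable orientation conventions, the curve $\gamma\times\{\frac12\}$ labelled by $\mu\in P_l$ acts by $\chi_\mu(\gamma)$. If a curve $\alpha$ meets $\gamma$ in $n$ points, then $n$ strands cross the annulus $\gamma\times[0,1]$, and the fusion rules give
\begin{equation}\label{band}
\Pi_\gamma(\lambda')\,\chi_\mu(\alpha)\,\Pi_\gamma(\lambda)=0\qquad\text{if }|\lambda'-\lambda|>n|\mu|.
\end{equation}

\medskip

(V3) \emph{Handlebody vectors.} Pushing the $b_i$ into $H$ and labelling them by $\vec\lambda\in P_l^g$ gives, after a common normalization, orthonormal vectors $e_{\vec\lambda}$ of weight $\lambda_i$ along $a_i$. We put $e=e_{\vec 0}$. The operator $\chi_\mu(b_i)$ acts on the $i$-th index by the fusion matrix of $\mu$. So by the Verlinde formula the unit vector
$$e'_{\vec\nu}=\sum_{\vec\lambda}\Big(\prod_i S_{\lambda_i\nu_i}\Big)e_{\vec\lambda},\qquad S_{\lambda\nu}=c_l\sum_{w\in W}\det(w)\,e^{-2i\pi(w(\lambda+\varrho),\,x_\nu)},$$
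has weight $\nu_i$ along $b_i$, suitably oriented. Here $|c_l|=|P/kQ^\vee|^{-1/2}$.

\medskip

(V4) \emph{Dimension and rationality.} By the Verlinde formula, $\dim\cV_l=O(k^d)$. The action of $\Gamma_g$ on $\End(\cV_l)$ is defined over a number field $K_l$ of degree $O(k)$. Indeed, the modular category is defined over $K_l=\QQ(e^{2i\pi/n_Gk})$, where $n_G$ depends only on $G$. The labelled graphs in $H$ then span a $K_l$-form of $\cV_l$ stable under curve operators. Each $\Theta_\gamma$ is a $K_l$-linear combination of the $\chi_\mu(\gamma)$, because the matrix $(\chi_\mu(x_\lambda))$ is invertible.

\subsection{The classical limit}

Let $G_c\subset G$ be a maximal compact subgroup. A curve $\delta$ defines a word in the free group $\pi_1(H)$, up to conjugacy, which can be evaluated at $u\in G_c^g$. The following fact is well known.

\begin{lem}\label{classical}
For fixed $\mu$ and $\delta$ we have
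$$\lim_{l\to\infty}\langle e,\chi_\mu(\delta)e\rangle=\int_{G_c^g}\mathrm{tr}_{V_\mu}\,\delta(u)\,du.$$
\end{lem}

\begin{proof}
Push $\delta$ into $H$ and cut $H$ along the discs bounded by the $a_i$. Let $Y_i$ be the tensor product of the labels of the strands through the $i$-th disc. Write its projector onto the invariants as $\sum_j y_jy_j^*$, with dual bases of $\Hom(\mathbf 1,Y_i)$ and $\Hom(Y_i,\mathbf 1)$. The coefficient of $e$ in $\chi_\mu(\delta)e$ is obtained by inserting these projectors and evaluating the resulting ribbon graphs in a ball.

For large $l$ the finitely many tensor products involved decompose as they do for $G$. The bases, braidings and dualities can then be taken to be specializations of fixed rational functions of a root of the quantum parameter $q$, regular at $q=1$. As $l\to\infty$ we have $q\to1$. The braidings tend to the flips, and the projectors tend to the averages over $G_c$. This gives the integral.
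\end{proof}

\section{Localized sequences of conformal blocks}

\subsection{Concentration along a curve}

For the rest of the paper $\Lambda$ is an arbitrary infinite set of levels. Vectors, operators and scalars are sequences indexed by $l\in\Lambda$, and we usually drop the index. Curves, mapping classes and the labels of marked points do not depend on $l$.

A sequence is \emph{moderate} if its norm is $O(k^n)$ for some $n$, and \emph{negligible} if its norm is $O(k^{-n})$ for every $n$. We write $v\approx v'$ if $v-v'$ is negligible. Let $\Pi_\gamma(>R)$ be the sum of the $\Pi_\gamma(\lambda)$ with $|\lambda|>R$. A moderate sequence of vectors $v$ is \emph{concentrated along $\gamma$} if
$$\Pi_\gamma(>k^{1/2+\eps})\,v\approx0\qquad\text{for every }\eps>0.$$
In this subsection $\Sigma$ may carry marked points.

\begin{lem}\label{fourier}
Let $\frac12\leq\beta<1$. Let $h$ be a sequence of smooth $W\ltimes Q^\vee$-invariant functions on $\tfr$ whose partial derivatives of order $j$ are uniformly $O(k^{j\beta})$, for each $j\geq0$. If $v$ is concentrated along $\gamma$, then $\Pi_\gamma(>k^{\beta'})\,h(\alpha)v\approx0$ for every curve $\alpha$ and every $\beta'>\beta$.
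\end{lem}

\begin{proof}
Put $R=k^{\beta''}$ with $\beta<\beta''<\min(\beta',1)$. The Fourier coefficient of $h$ at $\nu\in P\setminus\{0\}$ is $O((k^\beta/|\nu|)^j)$ for each $j$. Hence, in the supremum norm, $h\approx h'$, where $h'$ is the partial Fourier sum over $|\nu|\leq R$. Being $W$-invariant, $h'$ is a linear combination of characters $\chi_\mu$ with $|\mu|\leq R$. These $\mu$ lie in $P_l$ for large $l$.

We also have $v\approx v'$, where $v'=v-\Pi_\gamma(>R)v$. Thus $h(\alpha)v\approx h'(\alpha)v'$. By \eqref{band}, the weights of $h'(\alpha)v'$ along $\gamma$ have norm $O(R)$.
\end{proof}

Let $\varpi_1,\varpi_2,\dots$ be the fundamental weights and put
$$f=\sum_j(\dim V_{\varpi_j}-\chi_{\varpi_j}),\qquad L_\gamma=k\,f(\gamma).$$
The set of fundamental weights is stable under duality. So $f(x)$ is the sum of the terms $1-\cos2\pi(\nu,x)$ over all weights $\nu$ of the fundamental modules. It is non-negative and vanishes exactly on $Q^\vee$, and there are constants $c,C>0$ such that
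\begin{equation}\label{quadratic}
c|x|^2\leq f(x)\leq C|x|^2\qquad\text{on the closed alcove.}
\end{equation}
The operator $L_\gamma$ is positive and does not depend on the orientation of $\gamma$.

\begin{lem}\label{stability}
Let $\alpha,\gamma$ be curves and let $v$ be moderate.
\begin{enumerate}
\item The sequence $e^{-L_\gamma}v$ is concentrated along $\gamma$.
\item If $v$ is concentrated along $\gamma$, so is $e^{-tL_\alpha}v$, for any sequence $t$ in $[0,1]$.
\item If $v$ is concentrated along $\alpha$ and $\gamma$, so is $\Theta_\alpha^{\pm1}v$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{quadratic}.

For (2) we apply Lemma \ref{fourier} to $h=e^{-tkf}$ with $\beta=\frac12$. A derivative of order $j$ of $h$ is a sum of terms $\pm h\prod_i(tk\,\partial^{j_i}f)$ with $\sum j_i=j$. A factor with $j_i\geq2$ is $O(k^{j_i/2})$. Since $f$ is smooth, periodic and non-negative, we have $|\partial f|=O(\sqrt f)$. So a factor with $j_i=1$ is $O(k^{1/2}(tkf)^{1/2})$. The powers of $tkf$ are absorbed by $e^{-tkf}$, which gives the required bounds.

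For (3), let $0<\eps<\frac12$. Let $\kappa$ be a smooth radial function with compact support and values in $[0,1]$, equal to $1$ on the unit ball. Let $h$ be the sum of the $Q^\vee$-translates of
$$\kappa(k^{1/2-\eps}x)\exp\big(\pm i\pi(k|x|^2-|\varrho|^2/k)\big).$$
For large $l$ these translates have disjoint supports, and $h(x_\lambda)=\theta_\lambda^{\pm1}$ whenever $|\lambda+\varrho|\leq k^{1/2+\eps}$. As $v$ is concentrated along $\alpha$, we get $\Theta_\alpha^{\pm1}v\approx h(\alpha)v$. Lemma \ref{fourier} applies with $\beta=\frac12+\eps$. Since $\eps$ is arbitrary, $\Theta_\alpha^{\pm1}v$ is concentrated along $\gamma$. Concentration along $\alpha$ is clear.
\end{proof}

\subsection{Localized sequences}

We return to the surface without marked points. Let $\cL$ be the space of sequences which are concentrated along every non-separating curve. We call them \emph{localized}. By (V1), $\cL$ is stable under the unitary lifts of $\rho_l(\phi)$, for each $\phi\in\Gamma_g$. It is stable under $\chi_\mu(\alpha)$ for fixed $\mu$ by \eqref{band}, and under $e^{-tL_\alpha}$ by Lemma \ref{stability}. We put
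$$\Psi_a=\prod_{i=1}^ge^{-L_{a_i}},\qquad\Psi_b=\prod_{i=1}^ge^{-L_{b_i}},\qquad\Psi=\Psi_a\Psi_b.$$

\begin{prop}\label{localize}
If $v$ is moderate, then $\Psi^*v$ is localized.
\end{prop}

\begin{proof}
Let $X$ be the set of curves along which $\Psi^*v=\Psi_b\Psi_av$ is concentrated. It contains the $a_i$ and $b_i$ by Lemma \ref{stability} (1) and (2). It then contains the $c_i$, by the inequality in (V1). If $\alpha,\gamma\in X$, then $T_\alpha^{\pm1}(\gamma)\in X$ by Lemma \ref{stability} (3). So $X$ is stable under Lickorish's generators and their inverses. Since $\Gamma_g$ is transitive on non-separating curves, $X$ contains all of them.
\end{proof}

\subsection{The size of an operator}\label{size}

For $s\in\RR$, let $\cO^s$ be the space of sequences of operators $A$ which preserve $\cL$ and have the following property: for every $v\in\cL$ and every $\eps>0$ there is a negligible sequence $\eta$ such that
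\begin{equation}\label{order}
\|Av\|\leq k^{\eps-s}\|v\|+\eta.
\end{equation}
We have $\cO^s\cO^{s'}\subset\cO^{s+s'}$, and each $\cO^s$ is stable under $\Gamma_g$. The contractions $e^{-tL_\alpha}$ lie in $\cO^0$, and so does $L_{a_1}$ by \eqref{quadratic}.

These spaces are also stable under integration. Suppose that $A_l(t)$ is continuous in $t\in[0,1]$ for each $l$, and that $(A_l(t_l))\in\cO^s$ for every sequence $(t_l)$. Then $\int_0^1A(t)\,dt\in\cO^s$. Indeed, each norm to be estimated is at most the maximum over $t$ of the corresponding norm for $A_l(t)$, and we may choose $t_l$ realizing this maximum.

\section{The action of the Johnson subgroups}

In this section $\phi\in\cJ_g(m)$, with $m\geq2$, is represented as in section \ref{johnson}. We put
$$s=\frac{m-1}2,\qquad\Delta A=\phi\cdot A-A.$$
Iterating $\Delta(AB)=(\Delta A)(\phi\cdot B)+A\,\Delta B$ gives
\begin{equation}\label{leibniz}
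\Delta^n(AB)=\sum_{j=0}^n\binom nj(\Delta^jA)\,(\phi^j\cdot\Delta^{n-j}B).
\end{equation}

\subsection{Moving a marked point}

\begin{prop}\label{slowcurve}
If $\gamma$ is one of the curves $a_i,b_i$, then $\Delta^nL_\gamma\in\cO^{ns}$ for all $n\geq1$.
\end{prop}

\begin{proof}
Fix a fundamental weight $\mu$. Let $p'$ be the center of $D$, and let $\cV'_l$ be the space attached to $\Sigma$ with the points $p,p'$ labelled by $\mu,\mu^\dagger$. The radius from $p$ to $p'$, pushed into the cylinder, defines a map $\iota:\cV_l\to\cV'_l$ with $\|\iota\|^2=\chi_\mu(x_0)\leq\dim V_\mu$. This map intertwines the projectors of any curve disjoint from $D$.

A loop $w\in F$, framed by the chosen vector field, defines a braid in which $p$ travels along $w$. With the appropriate convention for composing loops, we obtain a unitary representation $M$ of $F$ on $\cV_l'$. We extend it linearly to $\ZZ F$. The diffeomorphism $\phi$ fixes $D$ and preserves the vector field up to homotopy. It therefore carries the closed framed braid of $w$ to that of $\phi(w)$. By (V2),
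\begin{equation}\label{natural}
\phi\cdot\big(\iota^*M(z)\iota\big)=\iota^*M(\phi(z))\iota\qquad(z\in\ZZ F).
\end{equation}

Let $w$ be a standard loop. Its closed braid is isotopic to the curve $w$ with some framing, so
\begin{equation}\label{closure}
\iota^*M(w)\iota=\theta_\mu^{\,r}\,\chi_\mu(w)
\end{equation}
for some integer $r$. Let $w^\pm$ be the boundary curves of a thin annulus around $w$, oriented like $w$, with $w^-$ disjoint from $D$. On the subspace of weights $\lambda^\pm$ along $w^\pm$, the operator $M(w)$ is a double braiding followed by a change of framing. It thus acts by the scalar
\begin{equation}\label{push}
(\theta_{\lambda^+}/\theta_{\lambda^-})^{\pm1}\,\theta_\mu^{\,r'},
\end{equation}
where the sign and the integer $r'$ depend only on $w$. Moreover $|\lambda^+-\lambda^-|\leq|\mu|$ by (V1).

Let $\cL'$ be the space of sequences in $\cV'_l$ which are concentrated along the $4g$ curves $w^\pm$. The last inequality shows that $\iota(\cL)\subset\cL'$. By \eqref{push} and Lemma \ref{stability} (3), $\cL'$ is stable under $M(F)$. For $|\lambda^-|\leq k^{1/2+\eps}$ the scalar \eqref{push} is $1+O(k^{\eps-1/2})$. Hence $M(w)-1$ satisfies \eqref{order} on $\cL'$ with exponent $\frac12$. The elements $w-1$, for $w$ standard, generate $I$ as a left ideal. So for every $z\in I^j$ the operator $M(z)$ satisfies \eqref{order} on $\cL'$ with exponent $j/2$.

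Now let $w$ be the standard loop isotopic to $\gamma$. By \eqref{natural} and \eqref{closure},
$$\Delta^n\chi_\mu(\gamma)=\theta_\mu^{-r}\,\iota^*M\big((\phi-1)^nw\big)\iota.$$
The left-hand side preserves $\cL$, being a combination of curve operators. By \eqref{augmentation} it lies in $\cO^{(nm+1)/2}$. Summing over $\mu$ and multiplying by $k$, we get $\Delta^nL_\gamma\in\cO^{(nm-1)/2}\subset\cO^{ns}$.
\end{proof}

\subsection{Almost invariant operators}

Let $\cA$ be the set of all $\Gamma_g$-translates of the two sequences of operators $\Psi$ and $L_{a_1}\Psi$.

\begin{prop}\label{slow}
For every $A\in\cA$ and every $n\geq0$ we have $\|\Delta^nA\|=O(k^{1-ns})$.
\end{prop}

\begin{proof}
Since $\cJ_g(m)$ is normal, we may assume that $A$ is $\Psi$ or $L_{a_1}\Psi$.

Let $L=L_\gamma$, where $\gamma$ is one of the $a_i,b_i$. We claim that $\Delta^ne^{-tL}\in\cO^{ns}$ for all $n\geq0$ and all sequences $t$ in $[0,1]$. This holds for $n=0$. Assume it up to $n$, and consider Duhamel's formula
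$$\Delta e^{-tL}=-t\int_0^1(\phi\cdot e^{-utL})\,(\Delta L)\,e^{-(1-u)tL}\,du.$$
Apply $\Delta^n$ and expand by \eqref{leibniz}. Each term of the integrand is a product of translates of $\Delta^{j_1}e^{-utL}$, $\Delta^{j_2+1}L$ and $\Delta^{j_3}e^{-(1-u)tL}$, with $j_1+j_2+j_3=n$. By induction and Proposition \ref{slowcurve}, it lies in $\cO^{(n+1)s}$ for every sequence $u$. The claim follows by section \ref{size}.

Using \eqref{leibniz} again, we see that $B=\Delta^nA$ lies in $\cO^{ns}$. The adjoint $B^*$ is a combination of translates of $\Psi^*$ or of $\Psi^*L_{a_1}$. By Proposition \ref{localize} it maps moderate sequences into $\cL$. Choose unit vectors $y$ with $BB^*y=\|B\|^2y$, and apply \eqref{order} to $v=B^*y$, which has norm $\|B\|$. We obtain
$$\|B\|^2\leq k^{1-ns}\|B\|+\eta$$
with $\eta\geq0$ negligible. Hence $\|B\|\leq k^{1-ns}+\sqrt\eta$.
\end{proof}

\section{Infinite monodromy for large level}

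\subsection{Eigenvalues of operators of finite order}

\begin{lem}\label{gap}
Let $E_l$ be Hilbert spaces of dimension $O(k^r)$. Let $\sigma_l$ be unitary operators of finite order on $E_l$ whose characteristic polynomials have coefficients in $K_l$. Let $x$ be a sequence of vectors such that
$$\|(\sigma-1)^nx\|=O(k^{C-n(r+3/2)})\qquad\text{for every }n\geq1,$$
with $C$ independent of $n$. Then $\sigma x\approx x$.
\end{lem}

\begin{proof}
An eigenvalue $\zeta\neq1$ of $\sigma_l$ is a root of unity, of order $N$ say. Its degree is
$$\varphi(N)\leq[K_l:\QQ]\dim E_l=O(k^{r+1}),$$
where $\varphi$ is Euler's function. Since $N=O(\varphi(N)^{1+\eps})$ for every $\eps>0$, we get $|\zeta-1|\geq4/N\geq k^{-r-5/4}$ for large $l$. The vector $(\sigma-1)x$ is orthogonal to the fixed space of $\sigma$. Therefore
$$\|(\sigma-1)x\|\leq k^{n(r+5/4)}\|(\sigma-1)^{n+1}x\|=O(k^{C-n/4})$$
for every $n$.
\end{proof}

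\subsection{Faithfulness on localized operators}

\begin{prop}\label{faithful}
Let $\psi\in\cI_g$. If $\psi\cdot A\approx A$ for all $A\in\cA$, then $\psi=1$.
\end{prop}

\begin{proof}
The elements with this property form a normal subgroup of $\Gamma_g$. By Lemma \ref{meridians} it is enough to show that, for each of them, $\delta=\psi(a_1)$ is null-homotopic in $H$. We have
$$L_\delta\Psi\approx L_\delta\,(\psi\cdot\Psi)=\psi\cdot(L_{a_1}\Psi)\approx L_{a_1}\Psi.$$
So the self-adjoint operator $Y=f(\delta)-f(a_1)$ satisfies $Y\Psi\approx0$, and hence $\Psi_b\Psi_aY\approx0$. Put
$$y=\Psi_aYe,\qquad y_{\vec\lambda}=\langle e_{\vec\lambda},y\rangle.$$
By \eqref{band} there is a constant $R$, independent of $l$, such that $y_{\vec\lambda}=0$ unless $|\lambda_i|\leq R$ for all $i$.

Fix $\vec\nu\in P_+^g$. The unit vector $e'_{\vec\nu}$ is an eigenvector of $\Psi_b$, with an eigenvalue tending to $1$ by \eqref{quadratic}. As $\Psi_by\approx0$, the number $\langle e'_{\vec\nu},y\rangle$ is negligible. By (V3) this means that
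\begin{equation}\label{exponentials}
\sum_{\omega\in\Omega}z_\omega\,e^{2i\pi(\omega,\vec\nu)/k}\approx0.
\end{equation}
Here $\Omega\subset P^g$ is the finite set of all $\omega=(w_i(\lambda_i+\varrho))_i$ with $w_i\in W$, $\lambda_i\in P_+$ and $|\lambda_i|\leq R$. Each $\omega$ determines $\vec\lambda$ and the $w_i$. The coefficient $z_\omega$ is independent of $\vec\nu$ and satisfies $|z_\omega|=|y_{\vec\lambda}|$.

Choose $\vec\nu_0\in P_+^g$ such that the numbers $(\omega,\vec\nu_0)$ are pairwise distinct, and use \eqref{exponentials} for $\vec\nu=j\vec\nu_0$ with $0\leq j<|\Omega|$. This is a Vandermonde system of fixed size. Its nodes lie on the unit circle, at mutual distances at least $c/k$ for some $c>0$ and large $l$. Its inverse is therefore moderate, and all the $z_\omega$ are negligible.

In particular $y_{\vec0}=e^{-gkf(x_0)}\langle e,Ye\rangle$ tends to $0$. Since $kf(x_0)\to0$ and $f(a_1)e=f(x_0)e$, we obtain $\langle e,f(\delta)e\rangle\to0$. Lemma \ref{classical} now gives
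$$\int_{G_c^g}\sum_j\big(\dim V_{\varpi_j}-\mathrm{tr}_{V_{\varpi_j}}\delta(u)\big)\,du=0.$$
The integrand is continuous and non-negative, and it vanishes only where $\delta(u)=1$. So $\delta(u)=1$ for all $u\in G_c^g$. As $G_c$ contains a free group of rank $g$, the word $\delta$ is trivial in $\pi_1(H)$.
\end{proof}

\subsection{Proof of the Theorem}

Let $\phi\in\cJ_g(4d+4)$, and suppose that $\rho_l(\phi)$ has finite order for all $l$ in an infinite set $\Lambda$. We must show that $\phi=1$.

Take $E_l=\End(\cV_l)$ with the Hilbert--Schmidt norm, and let $\sigma_l$ be the action of $\phi$. It is unitary and of finite order. By (V4) it is defined over $K_l$, and $\dim E_l=O(k^{2d})$. Let $A\in\cA$. In Proposition \ref{slow} we have $s=2d+\frac32$, so the Hilbert--Schmidt norm of $(\sigma-1)^nA$ is
$$O(k^{d/2+1-n(2d+3/2)}).$$
Lemma \ref{gap}, with $r=2d$, gives $\phi\cdot A\approx A$. By Proposition \ref{faithful}, $\phi=1$. \qed

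\begin{rem}\label{examples}
Let $\alpha,\beta$ be separating curves which cannot be made disjoint. Their twists generate a free group of rank two \cite[Chapter 3]{FM}. For $n\geq1$ put $\phi_1=T_\beta$ and $\phi_{j+1}=[T_\alpha^n,\phi_j]$. Then $\phi_{2d+2}$ is a non-trivial element of $\cJ_g(4d+4)$. Like every element of $\cI_g$, it is the topological monodromy of a loop in the moduli space of curves with level $3$ structure.

Since $\Theta_\alpha$ has finite order, we can choose $n$ so that $\rho_l(\phi_{2d+2})=1$ for all $l$ in any given finite set. The exceptional levels in the Theorem must therefore depend on the loop.
\end{rem}

\section{Free subgroups of the monodromy group}

We finally prove the Corollary. A non-abelian subgroup of $\cI_g$ contains a non-abelian free group \cite[Chapter 8]{I}. Passing to a term of its lower central series, we find two loops whose topological monodromies $\phi,\psi$ lie in $\cJ_g(8d+4)$ and do not commute. The Theorem applies to either of them, which gives the first assertion.

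Put $\Gamma=\langle\phi,\psi\rangle$, and suppose that $\rho_l(\Gamma)$ contains no non-abelian free group for all $l$ in an infinite set $\Lambda$. By the Tits alternative this group is virtually solvable. Its closure is compact, so the identity component of the closure is a torus. Let $\Gamma'_l\subset\Gamma$ be the preimage of this torus, a normal subgroup of finite index.

Decompose $E=\End(\cV_l)$ into the mutually orthogonal eigenspaces $E_\tau$ of $\Gamma'_l$, and write $A_\tau$ for the components of $A\in E$. In this section all norms are Hilbert norms. The space of $\Gamma'_l$-invariants in $\End(E)=E\otimes\overline E$ is $\bigoplus_\tau E_\tau\otimes\overline{E_\tau}$. It is defined over $K_l$ and has dimension $O(k^{4d})$. The group $\Gamma$ acts on it through a finite quotient, and commutes with the orthogonal projection onto it.

Let $A,A'\in\cA$. By Proposition \ref{slow} and the analogue of \eqref{leibniz} for tensor products,
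$$\|(\phi-1)^n(A\otimes\overline{A'})\|=O(k^{d+2-n(4d+3/2)}).$$
We project onto the invariants and apply Lemma \ref{gap} with $r=4d$. This gives, uniformly in $\tau$,
\begin{equation}\label{components}
(\phi\cdot A)_\tau\otimes\overline{(\phi\cdot A')_\tau}\approx A_\tau\otimes\overline{A'_\tau},
\end{equation}
and the same holds for $\psi$.

For any vectors $x,y$ there is a scalar $z$ of modulus one with $\|x-zy\|^2\leq2\|x\otimes\overline x-y\otimes\overline y\|$. Taking $A'=A$, we thus find scalars $z_\tau,z'_\tau$ of modulus one such that
$$(\phi\cdot A)_\tau\approx z_\tau A_\tau,\qquad(\psi\cdot A)_\tau\approx z'_\tau A_\tau.$$
The same argument for $\psi\cdot A$ shows that $\|(\phi\psi\cdot A)_\tau\|\approx\|A_\tau\|$. Put $u_\tau=(\phi\psi\cdot A)_\tau-z_\tau z'_\tau A_\tau$. Then $\|u_\tau\|\leq2\|A_\tau\|$ up to a negligible error. Applying \eqref{components} to the pair $(\psi\cdot A,A)$ shows that $\|u_\tau\|\,\|A_\tau\|$ is negligible. Hence $u_\tau$ is negligible, uniformly in $\tau$.

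Exchanging $\phi$ and $\psi$, and summing over the $O(k^{2d})$ indices $\tau$, we get $\phi\psi\cdot A\approx\psi\phi\cdot A$ for all $A\in\cA$. By Proposition \ref{faithful} the elements $\phi$ and $\psi$ commute, a contradiction. \qed

\end{document}
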